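\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\hX}{\widehat{\mathcal{X}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathbf{O}}
\newcommand{\St}{\mathrm{St}}

\title{Cusp-transitive hyperbolic manifolds with arbitrary cusp section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed flat manifold, of any dimension, is the cusp section of a finite-volume hyperbolic manifold with at most two cusps, on which the isometry group acts transitively. The hyperbolic manifold is orientable when the flat one is, and in this case the bound on the number of cusps is sharp. We obtain it from a $1$-cusped manifold with compact totally geodesic boundary.
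\end{abstract}

\maketitle

\section{Introduction}

A complete finite-volume hyperbolic manifold is called \emph{cusp transitive} when any of its cusps can be carried to any other by an isometry. The section of a cusp is a closed flat manifold, whose diffeomorphism class is the \emph{type} of the cusp. We determine which types occur in cusp-transitive manifolds.

Long and Reid \cite{LR2} and McReynolds \cite{Mc} showed that every closed flat manifold is the type of some cusp of some hyperbolic manifold, with no information on the remaining cusps. Farrell and Zdravkovska \cite{FZ} had asked for a single cusp. Among orientable manifolds this is too much to ask: the $\frac13$-twist and $\frac16$-twist flat $3$-manifolds are not cusp types of orientable $1$-cusped $4$-manifolds \cite{LR1}.

In dimension four, the $3$-torus and the $\frac12$-twist manifold occur in $1$-cusped manifolds \cite{KM,KS}, and the Hantzsche--Wendt manifold in a cusp-transitive one \cite{FKS}. Rizzi \cite{R} realized these three types and the $\frac14$-twist manifold by one method, and Chen and Rizzi \cite{CR} then realized all ten flat $3$-manifolds. These constructions start from particular Coxeter polytopes. The higher-dimensional examples we know of in the literature also come from special polytopes and lattices of low dimension; see \cite{R,St}. By Stover \cite{St}, no arithmetic manifold of dimension $n\ge30$ is cusp transitive.

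We remove all restrictions on the type and the dimension. The cases $n\le3$ are classical. Call a flat metric \emph{rational} if, up to scale, it takes rational values on the translation lattice. Such metrics are dense among the flat metrics of any closed flat manifold.

\begin{thm}\label{main}
Let $n\ge4$ and let $E$ be a closed flat $(n-1)$-manifold. There is a cusp-transitive hyperbolic $n$-manifold $M$ with at most two cusps, of type $E$. If $E$ is orientable, so is $M$. The cusp section can be chosen similar to any given rational metric on $E$.
\end{thm}

By \cite{LR1}, ``two'' cannot be replaced by ``one''. As in \cite{R}, we obtain $M$ from a $1$-cusped \emph{reflectofold}, that is, a hyperbolic manifold with boundary which is locally a Coxeter polytope. Ours has no corners.

\begin{thm}\label{refl}
Every closed rational flat manifold of dimension $n-1\ge3$ is, up to scale, the cusp section of a $1$-cusped finite-volume hyperbolic $n$-manifold with compact, possibly empty, totally geodesic boundary.
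\end{thm}

In particular the question of Farrell and Zdravkovska has a positive answer for orbifolds, with compact singular locus. One can also prescribe more symmetry.

\begin{cor}\label{groups}
For every finite group $F$, the manifold $M$ of Theorem \ref{main} can be replaced by one with $2|F|$ cusps, permuted simply transitively by a group of isometries $F\times\Z/2$. In particular every even number of cusps occurs.
\end{cor}

The idea of the proof is to surround a cusp by a closed hypersurface, and to view this hypersurface in a cobordism group $\G$. We show that the cusp can be closed up when its class vanishes. This requires cutting out all the cusps of an arithmetic orbifold, which we do by subtracting from it a smaller orbifold with similar cusps. We then show that the cusps of any arithmetic orbifold sum to zero in $\G$, and we produce enough arithmetic orbifolds to force every class to vanish.

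Our basic surgery is a geometric form of the canonical completion of Haglund and Wise \cite{HW}. The congruence arrangements of hyperplanes go back to Millson \cite{Mi}. Their use in Section \ref{ss:tiles} is modelled on the strict hyperbolization of Charney and Davis \cite{CD}, and on the gluings along tessellations in \cite{CR}.

We do not know how to get rid of the boundary in Theorem \ref{refl}.

\begin{quest}
Is every closed flat manifold the cusp type of a possibly non-orientable $1$-cusped hyperbolic manifold without boundary?
\end{quest}

Section \ref{s:red} reduces the theorems to three propositions. Section \ref{s:cube} constructs a cube complex and some of its quotients. The three propositions are proved in Sections \ref{s:glue}, \ref{s:close} and \ref{s:van}.

\section{Cusp-transitive manifolds from blocks}\label{s:red}

Put $d=n-1$. Fix a positive definite rational quadratic space $V_0$ of dimension $d$. Let $U$ be the lattice with isotropic basis $u,u^*$ and $\langle u,u^*\rangle=-1$, and let $V=V_0\perp(U\otimes\Q)$. We use the half-space model of $\HH^n$ with $\infty=u$ and boundary $V_0\otimes\R$.

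Let $\OO$ be the group of isometries of $V$ preserving $\HH^n$. It is dense in $\mathrm{Isom}(\HH^n)$ and transitive on rational ideal points, and it contains the affine isometries of $V_0$ and the rational dilations. An \emph{arithmetic group} is a subgroup $\Gamma<\OO$ commensurable with the stabilizer of a $\Z$-lattice. Its principal congruence subgroups are denoted by $\Gamma(N)$.

A discrete group is \emph{mirrored} if each of its non-trivial finite subgroups is generated by a reflection. We use the same word for the quotient orbifold, which is a manifold with totally geodesic boundary. A \emph{cusp group} is a mirrored finite-index subgroup $P$ of a maximal parabolic subgroup of an arithmetic group. We write $L$ for its translation lattice and $G=P/L$ for its point group. The group of a rational flat manifold is a cusp group, with $V_0=L\otimes\Q$.

\begin{lemma}[compare \cite{Mc}]
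Every cusp group is a maximal parabolic subgroup of a mirrored arithmetic group.
\end{lemma}
\begin{proof}
Let $P<\Gamma$. For $N$ sufficiently divisible, $P$ is maximal parabolic in $P\Gamma(N)$. Suppose that a non-trivial finite subgroup $F<\Gamma$ has a conjugate in $P\Gamma(N)$ for all $N$. By compactness $F$ is conjugate in $\mathrm{GL}_{n+1}(\widehat\Z)$ into the closure $\widehat P$ of $P$. As $H^2(F;L)=H^2(F;\widehat L)$, the image of $F$ in $G$ lifts to $P$. So $|F|=2$, and its generator has the trace of a reflection. We conclude because $\Gamma$ has finitely many conjugacy classes of finite subgroups.
\end{proof}

\begin{defn}
A \emph{block} is a finite-volume codimension-$0$ suborbifold of a complete mirrored hyperbolic orbifold, bounded by a smooth compact hypersurface transverse to the mirrors. It may be disconnected. It is \emph{tame} if it is compact and the holonomy of each component lies in a convex cocompact subgroup of a mirrored arithmetic group.

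Let $\G$ be the abelian group generated by the isometry classes of germs of closed connected cooriented hypersurfaces $S$ in such orbifolds. The relations are $S+\overline S=0$, where the bar reverses the coorientation, and $\partial Y=0$ for each tame block $Y$.
\end{defn}

\begin{prop}\label{class}
Each cusp group $P$ has a class $[P]\in\G$, depending only on its conjugacy class in $\OO$, such that:
\begin{enumerate}
\item $[P]$ is the boundary of a block whose only cusp is $P$;
\item the classes of the cusps of a mirrored arithmetic group sum to zero.
\end{enumerate}
\end{prop}

\begin{prop}\label{close}
Every tame block embeds in a closed mirrored orbifold.
\end{prop}

\begin{prop}\label{vanish}
If $P$ is torsion free, then $[P]=0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{refl}]
Let $\Psi$ be a block as in (1) for $P=\pi_1(E)$. Since $[P]=0$, there are tame blocks $Y,Y'$ such that $\partial\Psi+\partial Y-\partial Y'$ is a combination of terms $S+\overline S$. Let $Y''$ be the complement of $Y'$ in a closed mirrored orbifold. The boundary components of $\Psi\sqcup Y\sqcup Y''$ can be matched in pairs $S,\overline S$. Glue them, and let $R$ be the component containing the cusp. It is a complete mirrored orbifold with one cusp. The mirrors miss the cusp, so they are compact.
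\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\omega\colon\pi_1^{\rm orb}(R)\to\Z/2$ be the orientation character if $E$ is orientable, and the character counting crossings of the mirrors otherwise. It kills the cusp group and no reflection. So the cover defined by $\ker\omega$ is a manifold with one or two cusps, isometric to that of $R$ and permuted transitively by the deck group.
\end{proof}

\section{The cube complex}\label{s:cube}

Let $\Gamma$ be an arithmetic group. It is hyperbolic relative to its maximal parabolic subgroups, and its relatively quasiconvex subgroups are the geometrically finite ones \cite{Hr}. These are separable \cite{BHW}. Hence \cite[Theorem 1.8]{MM} gives:
\begin{itemize}
\item[(A)] Finite products of geometrically finite subgroups are closed in the profinite topology of $\Gamma$.
\end{itemize}

\subsection{Compact walls}

\begin{lemma}\label{cub}
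The group $\Gamma$ acts cocompactly on a $\mathrm{CAT}(0)$ cube complex $\X$ with convex cocompact hyperplane stabilizers. Each maximal parabolic subgroup is the stabilizer of a unique vertex, called a \emph{cusp vertex}. All other cell stabilizers are finite.
\end{lemma}
\begin{proof}
We first find a convex cocompact $K<\Gamma$ whose domain of discontinuity is the disjoint union of two non-empty $K$-invariant open sets.

Take finitely many $\Gamma$-orbits of integral spacelike vectors such that, at each parabolic point $z$, those orthogonal to $z$ span $z^\perp/z$. Sort them by norm and by residue mod $N$ into classes $\mathcal V_1,\dots,\mathcal V_k$. Within a class $\langle\eta,\eta'\rangle\equiv\langle\eta,\eta\rangle$ mod $N$. So for large $N$ the hyperplanes of a class are disjoint, and asymptotic ones have matching coorientations. Counting signed crossings from a base point $x_0$ gives each of them a \emph{level} in $\Z$. The group $\Gamma(N)$ shifts the levels of $\mathcal V_i$ by a homomorphism, which is non-zero on every parabolic translation transverse to a member of $\mathcal V_i$.

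Fix $R$ large in terms of $k$. The non-asymptotic pairs in $\mathcal V_i$ at distance at most $2R$ form finitely many orbits. So their levels differ by at most some $C$, and for a suitable multiple $N'$ of $N$ no such pair is congruent mod $N'$. Assign to each residue class mod $N'$ in $\mathcal V_i$ a level modulo a large prime. Choose these levels more than $C$ apart, and different from those of the hyperplanes within distance $R$ of $x_0$. Keep only the hyperplanes that have the level assigned to their residue class.

The remaining arrangement is invariant under a finite-index subgroup $\Gamma'$. It cuts the horospheres at each parabolic point into bounded cells. Let $\Pi$ be the closure of the complementary component containing $x_0$. At most $2k$ facet hyperplanes of $\Pi$ meet any ball of radius $R$. Indeed, those of one class are pairwise asymptotic with matching coorientations, which is impossible for three disjoint half-spaces.

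Seen from a point of $\Pi$, the half-spaces cut off by the facets give caps on the sphere. Put $c=4k+1$. We claim that a chain of caps of diameter at most $s$ has diameter at most $cs$. Otherwise there is such a chain with diameter in $(cs,(c+1)s]$. As $R$ is large, at most $2k$ of its caps have diameter above $s/c$. Removing them leaves a subchain of diameter above $(c-2k)s/(2k+1)=s$. This is a counterexample for $s/c$, and the descent cannot go on forever in a finite chain.

Let $D$ be a maximal connected union of caps. Seen from $x_0$, it is small. Let $D^+\subset\HH^n$ be the union of its half-spaces and of deep horoballs at the ideal vertices of $\Pi$ lying in $D$. Let $K<\Gamma'$ be the stabilizer of $\Pi$ and $D$. The frontier of $D^+$ lies in the thick part of $\Pi$, so $K$ acts on it cocompactly. A geodesic joining two limit points of $K$ lies in $\Pi$, hence goes boundedly deep into the horoballs. From each of its points $D$ has diameter $\pi$, so some cap of $D$ is large by the claim. Thus the geodesic stays near the frontier of $D^+$, and $K$ is convex cocompact. The two sides of the frontier give the required open sets.

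Since $\OO$ is dense and commensurates $\Gamma$, any two ideal points are separated in this way by a subgroup $\Gamma\cap gKg^{-1}$. By the boundary criterion \cite[Theorem 2.6]{EG1}, finitely many of these subgroups are dual to a cube complex on which $\Gamma$ acts relatively geometrically. This means that the action is cocompact, the maximal parabolic subgroups are elliptic, and every infinite cell stabilizer has finite index in one of them. Hyperplane stabilizers contain no parabolic element, so only vertices have infinite stabilizer.
\end{proof}

We subdivide $\X$, so that no element moves a vertex to an adjacent one. We use two general facts on relatively geometric actions.
\begin{itemize}
\item[(B)] If $H<\Gamma$ is geometrically finite and all its cusps have full rank, every compact subset of $\X$ lies in an $H$-cocompact convex subcomplex \cite{EG2}.
\item[(C)] A subgroup acting cocompactly on a convex subcomplex is geometrically finite \cite{EGN}. Its cusps correspond to the orbits of vertices with infinite stabilizer.
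\end{itemize}
Fix an equivariant piecewise linear map $\pi\colon\HH^n\to\X$ that sends a deep horoball at each parabolic point to the corresponding cusp vertex. The \emph{chamber} of a vertex is its preimage.

\subsection{Virtually abelian quotients}

\begin{lemma}\label{dih}
Let $\mathcal C$ be a finite family of closed convex sets, each cocompact under a convex cocompact subgroup of $\Gamma$. Let $P$ have finite index in $\Gamma_\infty$, with $P<L_1\rtimes G$ for a lattice $L_1$. Let $\Xi$ be a finite $G$-invariant set of non-zero linear forms, integral on $L_1$. For a finite-index normal subgroup $\Gamma'$ and $\xi\in\Xi$, let $\A_\xi$ and $\B_\xi$ be the unions of the $\Gamma'$-translates of the vertical hyperplanes $\{\xi\in\Z\}$ and $\{\xi\in\Z+\frac12\}$.

If the forms are small enough in terms of $\Gamma$ and $\mathcal C$, then for all sufficiently deep $\Gamma'$:
\begin{enumerate}
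\item no $\Gamma$-translate of a member of $\mathcal C$ meets both $\A_\xi$ and $\B_\xi$;
\item the affine action of $P$ on $\R^\Xi$ that makes $x\mapsto(\xi(x))_\xi$ equivariant extends to a homomorphism
\[\theta\colon P\Gamma'\to\Z^\Xi\rtimes G^\pm,\qquad G^\pm=\{\pm1\}^\Xi\rtimes G.\]
\end{enumerate}
A subgroup of $\Gamma'$ has finite image under $\theta$ if it preserves a convex set which, for each $\xi$, misses $\A_\xi$ or $\B_\xi$.
\end{lemma}
\begin{proof}
Add to $\mathcal C$ a ball whose translates cover the thick part, so that (1) will imply $\A_\xi\cap\B_\xi=\emptyset$. The translates of the members of $\mathcal C$ avoid a horoball at $\infty$, so they have bounded Euclidean diameter. If $\xi$ is small, none meets two of the vertical hyperplanes of $\xi$.

Fix vertical hyperplanes $a,b$ of the two kinds. The set of $\gamma$ such that some translate meets both $a$ and $\gamma b$ is a finite union of products $\Gamma_a\gamma_1K\gamma_2\Gamma_b$, with $K$ convex cocompact. It misses $L$. By (A) it misses $\Gamma'L$ when $\Gamma'$ is deep. There are finitely many $L$-orbits of $a$ and $b$, so (1) follows. In the same way we arrange that the only hyperplanes of $\A_\xi\cup\B_\xi$ through $\infty$ are the original ones.

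Cut $\R$ at the points of $\frac12\Z$. Assign an interval to each component of the complement of $\A_\xi\cup\B_\xi$, so that crossing $\A_\xi$ (resp.\ $\B_\xi$) moves to the next interval through its integral (resp.\ non-integral) endpoint. This is consistent because $\A_\xi\cap\B_\xi=\emptyset$. It is unique up to $x\mapsto\pm x+j$ with $j\in\Z$, and we normalize it to agree with $\xi$ near $\infty$. The resulting map to the cubes of $\R^\Xi$ is equivariant for a unique $\theta$. It is bounded on a convex set as in the last assertion.
\end{proof}

Call a torsion-free normal subgroup $\Delta\lhd\Gamma$ \emph{special} if the following holds for any hyperplanes $a,a'$ adjacent to a vertex $y$. If a $\Delta$-translate of $a'$ equals (resp.\ crosses) $a$, then so does a $\Delta_y$-translate.

For a set $S$ of hyperplanes of $\X/\Delta$, let $W_S$ be the right-angled Coxeter group in which crossing hyperplanes commute. If $\Delta$ is special, $W_S$ acts on the vertices of $\X/\Delta$, each generator exchanging the ends of its dual edges \cite{HW}. The word read along a path takes its initial vertex to its final vertex.

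\begin{lemma}\label{ker}
Let $\Gamma_0<\Gamma$ have finite index. Let $\mathcal Z$ be a finite family of convex subcomplexes, each cocompact under a convex cocompact subgroup, representing all orbits of closed hyperplane carriers. There is a normal subgroup $\Theta\lhd\Gamma$, contained in $\Gamma_0$ and acting freely on $\X$, with $Q=\Gamma/\Theta$ virtually abelian, such that:
\begin{itemize}
\item[(i)] every translate of a member of $\mathcal Z$ has finite image in $\hX=\X/\Theta$;
\item[(ii)] $\Theta$ is special;
\item[(iii)] if two such images share an edge, the stabilizers in $Q$ of two distinct cusp vertices of their union have finite intersection;
\item[(iv)] there is a free abelian normal subgroup $A\lhd Q$ of finite index whose preimage $\Gamma_A$ is special and contained in $\Gamma_0$, and in which the cusp lattices of $\Gamma_A$ are primitive.
\end{itemize}
\end{lemma}
\begin{proof}
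We may assume $\Gamma_0$ torsion free. Apply Lemma \ref{dih} at each cusp, with $P$ a lattice and $\Xi$ a basis. Intersecting the conjugates of the kernels and of $\Gamma_0$ gives a normal subgroup with no parabolic elements and with virtually abelian quotient, satisfying (i).

By (i), only finitely many $\Gamma$-orbits of pairs $a,a'$ adjacent to a common vertex have intersecting images. The set of $\gamma$ for which $\gamma a'$ equals or crosses $a$ is a finite union of double cosets of their stabilizers. By (A), intersecting with a deep normal subgroup gives a group $\Theta_1$ satisfying (i) and (ii).

For (iii), let $Y$ range over the unions in $\X/\Theta_1$ described there, and let $S(Y)$ be the finite set of hyperplanes meeting $Y$. There are finitely many orbits of $Y$. Let $F$ be a finite group containing the permutation groups through which the $W_{S(Y)}$ act on vertices. Choose a free abelian normal subgroup $A_1$ of finite index in $\Gamma/\Theta_1$, so sparse that for all $Y,Y'$ at most one $A_1$-translate of $S(Y')$ has a hyperplane meeting one of $S(Y)$.

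Given $Y'$ and a homomorphism $\chi\colon W_{S(Y')}\to F$, label the edges of $\X$ in the wreath product $A_1^F\rtimes F$, where $A_1$ is identified with the factor indexed by $1$. An edge dual to $\alpha s$, with $\alpha\in A_1$ and $s\in S(Y')$, gets the label $\alpha\chi(s)\alpha^{-1}$. All other edges get the label $1$. The product $\ell(o,o')$ of the labels along a path depends only on its endpoints. So $\gamma\mapsto\ell(o,\gamma o)\bar\gamma$ is a homomorphism on the preimage of $A_1$, where $\bar\gamma\in A_1$ is the image of $\gamma$. Let $\Theta<\Theta_1$ be the intersection of the finitely many kernels obtained in this way. It is normal in $\Gamma$, with virtually abelian quotient.

On any $Y$, each labelling is conjugate to one given by a homomorphism $W_{S(Y)}\to F$. So (i) persists, as does (ii). Join two cusp vertices $v\ne v'$ as in (iii) by a path lying over some $Y$, with word $w\in W_{S(Y)}$. If all $\chi$ killed $w$, the path would close up in $\X/\Theta_1$ and have trivial labels, so it would close up in $\hX$. Hence $\chi(w)\neq1$ for some $\chi$. Taking $o=v$, the translations at $v$ and at $v'$ embed in the distinct factors of $A_1^F$ indexed by $1$ and $\chi(w)$. This proves (iii).

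Finally let $A_0\lhd Q$ be free abelian of finite index. The elements of $A_0$ that make two hyperplanes adjacent to a given vertex $y$ meet lie in finitely many cosets of $A_0\cap Q_y$. For $\rho$ sufficiently divisible, $\rho A_0$ misses the non-trivial cosets, and $\rho A_0\cap Q_y$ is primitive in $\rho A_0$. Then $A=\rho A_0$ satisfies (iv).
\end{proof}

\section{The barriers}\label{s:glue}

In this section $\Gamma$ is mirrored and $\Theta$ is as in Lemma \ref{ker}. Covers $X$ of the orbi-complex $\X/\Gamma$ correspond through $\pi$ to covers $O$ of $\HH^n/\Gamma$.

\subsection{Regluing}
A \emph{piece} is a finite orbi-complex $Y$ with a local isometry to $\X/\Gamma$. Equivalently, it is a finite union of quotients $Z/H$, with $H<\Gamma$ cocompact on a convex subcomplex $Z$. We write $|Y|$ for the union of the sets $\pi^{-1}(Z)/H$.

The \emph{star} $\St(y)\subset\hX$ of a vertex $y\in Z$ is the image of $y$ and of the open carriers of the hyperplanes dual to edges of $Z$ at $y$. A \emph{placement} of $Y$ in a cover $X$ is a choice, for each vertex $y$ of $Y$, of a map $h_y\colon\St(y)/H_y\to X$ over $\X/\Gamma$. We require that, away from the centres $y$, these maps be orbifold embeddings with disjoint images.

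\begin{lemma}\label{reglue}
Given a placement, one can cut $X$ along the hyperplanes of the stars and reglue it to a cover $X'$, with a map $Y\to X'$ that agrees with $h_y$ on the half-cubes at $y$.
\end{lemma}
\begin{proof}
Pull everything back to $\hX$. What follows is canonical, hence $Q$-equivariant. An edge $yy'$ of $Y$ with hyperplane $a$ gives two hyperplanes $h_y(a)$ and $h_{y'}(a)$, both mapping isomorphically to $a$. Cut along them and reglue crosswise.

Consider a cube crossed by $j$ cut hyperplanes. They belong to a single star, so they are dual to edges $e_1,\dots,e_j$ at one vertex $y$. By specialness and convexity these edges span a cube of $Y$. Its $2^j$ vertices give, through their stars, $2^j$ lifts of the same cube of $\hX$. Applying the same argument at each vertex shows that these lifts are cut by exactly the corresponding hyperplanes. The regluing permutes their orthants and yields $2^j$ cubes again. So $X'$ is a cover. By construction the half-cubes at the points $h_y(y)$ fit together as they do in $Y$.
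\end{proof}

Thus $O$ and $O'$ are isometric outside a compact set, and $|Y|$ maps to $O'$ by a local isometry. This map is injective on a subset whose parts in the various chambers are embedded disjointly by the $h_y$.

Let $y$ be a vertex and let $T<\Gamma_y$ be finite or of finite index. Take finitely many $T$-orbits of translates of members of $\mathcal Z$ containing $y$, and let $S$ be the set of hyperplanes of $\hX$ meeting their images. Let $Z_y$ be the component of $y$ in the union of the cubes of $\X$ whose hyperplanes all project into $S$. It is convex. By (i), its stabilizer $H=H_0\rtimes T$ in $\Theta T$ acts cocompactly on it, where $H_0=H\cap\Theta$. By (iii), no vertex outside $Hy$ has infinite stabilizer in $H$. So by (C), $H$ is convex cocompact if $T$ is finite, and geometrically finite with the single cusp $T$ otherwise. We use this construction twice.

\begin{lemma}\label{group}
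Let $P<\Gamma$ be a cusp group and $K_1,\dots,K_j<\Gamma$ convex cocompact. There is a geometrically finite $H=H_0\rtimes P<\Gamma$ with the single cusp $P$, such that $H_0$ contains a finite-index subgroup of each $K_i$. Moreover, the intersection of $H$ with any $\Gamma$-conjugate of $K_i$ has finite image in $P$.
\end{lemma}
\begin{proof}
By (B), we may include in $\mathcal Z$ a $K_i$-cocompact convex subcomplex containing the vertex of $P$.
\end{proof}

Second, for a vertex $y$ of a piece $Y$, take $T=H_y$ and the carriers of the hyperplanes of $\St(y)$. Call the resulting group $H_y^*$, and put $O_y=\HH^n/H_y^*$. The stars give the \emph{standard placement} of $Y$ in $\bigsqcup_y\X/H_y^*$.

\begin{lemma}\label{std}
Regluing $\bigsqcup_yO_y$ gives a finite union $O'$ of geometrically finite orbifolds in which $|Y|$ embeds. Its cusps are the infinite groups $H_y$.
\end{lemma}
\begin{proof}
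The cuts and their carriers lie in the locally convex subcomplexes $Z_y/H_y^*$. These reglue to a piece, since links of vertices are unchanged. The nearest-point retractions onto the $Z_y$ respect the cuts, so $X'$ deformation retracts onto this piece. Now apply (C).
\end{proof}

\subsection{The class of a cusp}
Let $P<\Gamma$ be a cusp group with vertex $v$. Let $H<\Gamma$ be geometrically finite with the single cusp $P$, containing finite-index subgroups of the stabilizers of the hyperplanes adjacent to $v$. A \emph{barrier} is a block in such an $\HH^n/H$ that contains the preimages of these hyperplanes and of the half-cubes at $v$.

\begin{proof}[Proof of Proposition \ref{class}]
If a barrier $\Psi$ lies in a larger block $\Psi'\subset\HH^n/H$, the difference is tame. Indeed, by (B), $\pi(\Psi')$ lies in a piece $Z/H$. A component of the difference maps into a component of the complement of the hyperplanes adjacent to $v$, and not into the one containing $v$. That component retracts onto a piece with finite vertex groups, and (C) applies.

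In particular all barriers in the orbifold $O_v$, built from $P$ and all the edges at $v$, have the same boundary in $\G$. Call it $[P]$.

Let $\Psi$ be any barrier for $P$. Choose a piece $Y=Z/H$ containing $\pi(\Psi)$ and the carriers adjacent to $v$, and apply Lemma \ref{std}. Take blocks $B_y\subset O_y$ containing the cuts and the parts of $\Psi$, with $B_v$ a barrier. All other $B_y$ are tame. They reglue to a block $B'\subset O'$ with $\partial B'=[P]$. Now $\Psi$ is a barrier in its component of $O'$, and the other components are convex cocompact. So $\partial\Psi=\partial B'=[P]$ in $\G$.

Given two choices of $\Gamma,\X,\pi$ for the same $P$, Lemma \ref{group} in the intersection of the two arithmetic groups provides a block that is a barrier for both. Hence $[P]$ is independent of all choices, and invariant under conjugation. This proves (1).

For (2), do the same with $Y=\X/\Gamma$. One component of $O'$ is $\HH^n/\Gamma$, and the others are convex cocompact. So $\partial B'=0$ in $\G$, and $\partial B'$ is the sum of the classes of the cusps.
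\end{proof}

\section{Closing up tame blocks}\label{s:close}

In this section we prove Proposition \ref{close}. We embed the same barriers at all cusps of two arithmetic orbifolds $M^-$ and $M^+$, where the cusps of $M^+$ are $\lambda$ times larger. The complement of the barriers in $M^-$ then also fits inside $M^+$, and we cut it out.

\subsection{Setting}
Let $Y_0$ be a connected tame block. Choose $\Gamma_0$ to be a deep congruence subgroup. By (B) and Lemma \ref{std}, $Y_0$ embeds in a regluing of compact blocks of some $O_y$. If these blocks embed in closed orbifolds, we can reglue the closed orbifolds instead. So we may assume that the holonomy of $Y_0$ lies in $\Theta\langle r\rangle$, with $r$ a reflection or the identity.

Replace $\Gamma$ by $\Gamma_A\langle r\rangle$. Then $Q<\Z^k\rtimes\langle\sigma\rangle$, where $\sigma$ is an involution and $\Z^k$ is the sum of $A$ and some extra factors. These are added so that the fixed space of $\sigma$ has dimension $k^+$ with $d\le k^+<k$. Each cusp group $P$ of $\Gamma$ has lattice $L$ primitive in $\Z^k$, and its point group is trivial or generated by a reflection. In the second case put the origin on the hyperplane of a reflection or glide reflection of $P$. For odd $\rho$, the dilates $P_\rho$ and $L_\rho$ by $\rho$ are subgroups of $P$.

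Fix an equivariant map $f\colon\HH^n\to\R^k$, constant along vertical geodesics in deep horoballs. Assign points of $\R^k$ equivariantly also to the cells of $\X$ with finite stabilizer. In the cover defined by the action on $\Omega_\rho=(\Z/\rho)^k$, the point $x$ of the sheet $\omega$ has the \emph{position} $f(x)-\omega\in\R^k/\rho\Z^k$, well defined up to $\sigma$. The \emph{reserved region} is the $\varepsilon\rho$-neighbourhood of the $2$-torsion points of this torus.

A vertex $y$ with finite group is placed by choosing a sheet fixed by $H_y$. If $H_y=1$, this lets us translate the position of the star by any vector of $\Z^k$. If $H_y$ is generated by a reflection, we call $y$ a \emph{mirror vertex}. Its star can be centred near a $2$-torsion point, and translated from there by any $\sigma$-invariant vector. We count as part of the star the compact part of the chamber that we need. Stars in the reserved region are then embedded disjointly as soon as their positions are disjoint modulo $\sigma$, and those of non-mirror vertices are disjoint from their own $\sigma$-images.

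We choose, in this order, a small $\varepsilon$, a large odd $\lambda$, a large $w$ and a large odd $\rho$. The constants $c,C$ depend only on $\Gamma$ and $\varepsilon$. The word ``bounded'' and the symbol $O(\cdot)$ allow dependence on everything but $\rho$.

Let $\Omega$ be a $\langle\sigma\rangle$-set with $\lambda^{k-d}$ points, of which $\lambda^{k^+-d+1}$ are fixed. Let $M^+$ and $M^-$ be the covers defined by $\Omega_{\lambda\rho}$ and $\Omega_\rho\times\Omega$. In both sets $L$ has $(\lambda\rho)^{k-d}$ orbits. If $P\ne L$, then $(\lambda\rho)^{k^+-d+1}$ of these are $P$-invariant. So the cusps of $M^-$ and $M^+$ can be matched, in such a way that a cusp with group $P'\in\{P_\rho,L_\rho\}$ corresponds to one with group $\delta P'\delta^{-1}$. Here $\delta$ is the dilation by $\lambda$.

\subsection{Sparse barriers}
Let $P$ be a cusp group of $\Gamma$, with vertex $v$. Apply Lemma \ref{group} in $\Gamma\cap\delta^{-1}\Gamma\delta$. Let the $K_i$ represent the hyperplane stabilizers of $\X$ and their conjugates by $\delta^{-1}$, including those of the $P$-orbits of hyperplanes adjacent to $v$. We get $H=H_0\rtimes P$, and both $H$ and $\delta H\delta^{-1}$ lie in $\Gamma$.

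Choose a compact set $\kappa\subset\HH^n/H_0$ whose $P$-translates cover the chamber of $v$ outside some horoball contained in it. Include in $\kappa$ the preimage of the open carrier of one hyperplane from each $P$-orbit adjacent to $v$. Next choose a $\Gamma$-invariant family of horoballs $B$, so deep that they miss the lifts of all the sets $\kappa$, $\delta\kappa$ and $Y_0$. Finally extend $\kappa$ vertically in the chamber of $v$, up to $B$.

We call the elements $p\in P$ \emph{sites}, and locate them at $p(0)$. For a $P'$-invariant set $I$ of sites, let $\Psi(I)$ be a small regular neighbourhood of $(B\cup I\kappa)/P'$ in $\HH^n/H_0P'$.

By (B), a neighbourhood of the lift of $\kappa$ maps into an $H$-cocompact convex subcomplex $Z$. The hyperplanes of $Z/H_0$ are finite. Take the cubes of $Z/H_0$ whose hyperplanes all meet the cells hit by $\Psi(I)$, together with the vertices of those cells. Modulo $P'$ they form a piece $Y^-(I)$ with $\Psi(I)\subset|Y^-(I)|$. Doing the same for $\delta H\delta^{-1}$ gives a piece $Y^+(I)$ whose realization contains a copy of $\Psi(I)$.

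Each of these pieces has one \emph{main} vertex with infinite group. All its edges lie within a distance $D$ of $I$, with $D$ independent of $w$ and $\rho$. The other vertices have finite groups and bounded stars, and lie at bounded distance from $I$.

\subsection{Choosing the sites}
Take coordinates $x_1,\dots,x_d$ on $V_0$, integral on the sites, such that the reflection in the point group, if any, changes only the sign of $x_d$. For $s\in(\R/\rho\Z)^d$, the \emph{grid} of $s$ is the set of sites with $x_i$ within $w$ of $\pm s_i$ for some $i$. It is $P_\rho$-invariant.

For a matched pair of cusps, call $s$ \emph{good} if $s_d$ is at distance at least $\varepsilon\rho$ from $\frac\rho2\Z$, and the grid is at distance at least $\varepsilon\rho$ from the reserved regions of both $M^\pm$. After rescaling, the positions of a cusp form a translate of one of finitely many subtori. So at least half of the values of $s$ are good when $\varepsilon$ is small in terms of $\Gamma$. Choose a good $s$ at random, independently for each matched pair.

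We want to place the main vertices at the cusps. Their stars can collide only through two distinct cusp vertices $v,v'$ of $\hX$, on the same sheet, with adjacent hyperplanes that meet. We then call $v'$ a \emph{neighbour} of $v$. A site of $v$ and a site of $v'$ \emph{clash} if, in $M^+$ or $M^-$, two such hyperplanes are dual to edges within distance $D$ of them. By (iii) the lattices of $v$ and $v'$ span transverse subspaces of $\R^k$. So the clashing sites of $v$ and $v'$ lie in sets of diameter at most some $D'$, independent of $w$ and $\rho$.

Consider a ball of sites of radius $Cw$ in a cusp of $M^\pm$. Boundedly many neighbours have a site clashing with it. At most two of them project to the same cusp of $M^\pm$, because the cusp lattices are primitive and $\rho$ is large. For each neighbour, the probability that one of these sites is in its grid is $O(1/\rho)$. The probability that this happens over $k+1$ distinct cusps is $O(\rho^{-k-1})$, and there are $O(\rho^k)$ balls. So we can choose the grids so that, in every such ball, the sites that clash with a grid site are covered by $4k$ sets of diameter $D'$.

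For each matched pair let $I$ be the grid minus these sites. The stars of the main vertices are now embedded and disjoint in both $M^\pm$, and they avoid the reserved regions.

Fix $R$, independent of $w$ and $\rho$, larger than the distance between any two sites $p,p'$ for which $p\kappa$ and $p'\kappa$ meet a common cube at $v$ near the chamber, or carry crossing hyperplanes adjacent to $v$. Join two sites outside $I$ when their distance is at most $R$, and call the components \emph{clusters}. If $w$ is large compared with $k(D'+R)$, no cluster crosses a slab of the grid. So each cusp has at most $C$ \emph{large} clusters, of diameter at most $C\rho$. The remaining clusters are bounded holes in the grid.

\subsection{The subtraction}
There are $O(\rho^{k-d})$ cusps, of which $O(\rho^{k^+-d+1})$ have mirrors, and the grids meet the mirrors transversally. So the pieces $Y^\pm(I)$ have altogether $O(\rho^{k-1})$ non-main vertices, of which $O(\rho^{k^+-1})$ are mirror vertices. The same bounds hold for the holes. For large $\rho$, this many bounded stars fit in any fixed fraction of the reserved region.

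Place the $Y^-(I)$ in $M^-$ in this way, and apply Lemma \ref{reglue}. We get an orbifold $M^-_1$ containing disjoint copies of the blocks $\Psi(I)$, one at each cusp. The parts of these blocks in a cusp chamber are disjoint: the non-main parts lie in the reserved region and below $B$. Let $M_0$ be the closure of the complement. It is compact.

In the cube complex of $M_1^-$, delete the open carriers of the hyperplanes whose preimages lie in some $p\kappa$ with $p\in I$, as chosen above. Then split each cusp vertex into one vertex for each orbit of clusters, sharing out the remaining edges according to their sites. By the choice of $R$, this separates only components of the link. The result is a piece $Y_1$ with finite vertex groups. A point of $M_0$ in a cusp chamber lies in some $p\kappa$ with $p\notin I$, and we assign it to the cluster of $p$. This lifts $M_0$ to $|Y_1|$.

Apart from the holes, $Y_1$ has vertices of four kinds. The star of an ordinary vertex, meaning one that does not come from a cusp, has diameter at most $C$. The star of a large cluster lies within distance $C$ of a $d$-disc of radius $C\rho$, parallel to one of the finitely many cusp lattices. Divide the reserved region of $M^+$, which has radius $\varepsilon\lambda\rho$, into balls, one for each kind, direction and $2$-torsion point. Packing parallel translates in each ball gives the following counts.
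\[
\begin{array}{l|l|l}
\text{kind}&\text{number, at most}&\text{room, at least}\\\hline
\text{ordinary vertex}&C\lambda^{k-d}\rho^k&c(\lambda\rho)^k\\
\text{ordinary mirror vertex}&C\lambda^{k^+-d+1}\rho^{k^+}&c(\lambda\rho)^{k^+}\\
\text{large cluster}&C(\lambda\rho)^{k-d}&c(\lambda\rho)^k\rho^{-d}\\
\text{large mirror cluster}&C(\lambda\rho)^{k^+-d+1}&c(\lambda\rho)^{k^+}\rho^{1-d}
\end{array}
\]
So there is room for all of them when $\lambda^{d-1}>C/c$. This is the only condition on $\lambda$. In further balls we place the holes, the non-main vertices of the $Y^+(I)$, and a piece with finite vertex groups containing $\pi(Y_0)$.

Lemma \ref{reglue} now gives a mirrored orbifold containing disjoint copies of $Y_0$, of $M_0$, and of the $\Psi(I)$, one at each cusp. Disjointness in the cusp chambers holds as before, since $\delta B\subset B$. Remove the interiors of $M_0$ and of the $\Psi(I)$. What is left is compact. Its boundary consists of two copies of the hypersurfaces $\partial\Psi(I)$, with opposite coorientations. Gluing them gives a closed mirrored orbifold containing $Y_0$. \qed

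\section{The classes of the cusps}\label{s:van}

\subsection{Torsion}
For a cusp group $P$, let $\G_P<\G$ be generated by the classes of the finite-index subgroups of $P$ with smaller point group.

\begin{lemma}\label{tors}
Let $g=|G|$.
\begin{enumerate}
\item Suppose that some element of prime order $q$ in $G$ has no lift of finite order in $P$. Then $q^s[P]\in\G_P$, with $s$ bounded in terms of $d$ and $g$.
\item There is $t=t(d,g)>0$ that kills the class of every cusp group with point group of order at most $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the origin so that $P<L_1\rtimes G$ with $L_1=\frac1gL$. Let $\Xi$ be the $G$-orbit of a basis of the dual of $L_1$, so that $|\Xi|\le dg$. Take a mirrored $\Gamma>P$, and let $\mathcal C$ consist of convex hulls of preimages of open carriers. Replace $P$ by its dilate by a large integer congruent to $1$ mod $g$. This is a subgroup of $P$ with the same class, and its forms are small. By Lemma \ref{ker}(iv), we may take $\Gamma'$ in Lemma \ref{dih} to be special, with $\Gamma'_\infty<P$.

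Let $W$ be the Coxeter group of all hyperplanes of $\X/\Gamma'$, and $F$ the symmetric group on its vertices. Let $v$ be the vertex of $\infty$. Let $\Gamma''$ consist of the $\gamma\in\Gamma'$ such that the word of a path from $v$ to $\gamma v$ is killed by every $\chi\colon W\to F$. It is normal of finite index in $\Gamma$. From now on use $\A_\xi,\B_\xi$ and $\theta$ for $\Gamma''$.

Suppose that a parabolic point $z$ lies on hyperplanes of both $\A_\xi$ and $\B_\xi$. Following them, we join the vertex of $z$ to $\Gamma''v$ by two paths. By Lemma \ref{dih}(1) for $\Gamma'$, their words $w_1,w_2$ involve disjoint sets of generators. They have the same image under every $\chi$. Composing $\chi$ with the retraction onto the generators of $w_1$ shows that $\chi(w_1)=1$. So the first path closes up in $\X/\Gamma'$, and then in $\X/\Gamma''$. That is, $z\in\Gamma''\infty$. Hence \emph{every cusp group of $\Delta=P\Gamma''$ other than $P$ has finite image under $\theta$}.

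Let $q$ be a prime, $e$ the $q$-part of $|G^\pm|$, and $m$ a power of $q$. The group $\Delta$ acts on $(\Z/m)^\Xi$ in two ways: linearly through $G^\pm$, and affinely through $\theta$ with its translation part multiplied by $e$. On a finite subgroup of $\Z^\Xi\rtimes G^\pm$, the translation cocycle is killed by $|G^\pm|$. So $e$ times this cocycle is a coboundary mod $m$. The two actions are therefore isomorphic on all the other cusp groups. By Proposition \ref{class}(2), the sum of the classes of the stabilizers, over the orbits of $P$, is the same for both actions. For the linear action this sum is $m^a[P]$ modulo $\G_P$, where $a$ is the number of $G$-orbits in $\Xi$.

For (1), let $g_q$ be the $q$-part of $g$, and take $m=eg_q^2$. The stabilizers of the affine action have lattice $g_qL$. If one of them had point group $G$, the class of $P$ in $H^2(G;L)$ would be divisible by $g_q$. It would then have trivial $q$-part, contrary to the hypothesis. So $m^a[P]\in\G_P$.

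If (1) applies to no prime, every element of prime order in $G$ lifts to a reflection. Then $G$ is trivial or generated by one reflection. Take $q=m=3$, so that $e=1$. The affine action has $3^{a-b}$ orbits with full point group, where $b=\dim V_0^G>0$. Their stabilizers are conjugate to the dilate of $P$ by $3$. So $(3^a-3^{a-b})[P]\in\G_P$. In all cases the coefficient is bounded in terms of $d$ and $g$, and (2) follows by induction on $g$.
\end{proof}

\subsection{Holonomy of prime power order}\label{ss:tiles}

\begin{lemma}\label{pgroup}
If $P$ is torsion free and $G$ is a $p$-group, then $[P]=0$.
\end{lemma}
\begin{proof}
Let $t=t(d,2|G|)$ and $m=t\cdot d!$. We build a mirrored arithmetic orbifold whose cusps are $\mu$ copies of $P$, with $\mu$ prime to $t$, and other cusps occurring with multiplicities divisible by $t$.

\smallskip\noindent\emph{The tiling.}
Every finite $p$-subgroup of $\mathrm{GL}_d(\Q)$ is conjugate into a wreath product $S_p\wr S_j$ acting in the standard way \cite[\S1]{Se}. So $V_0$ is a direct sum of lines fixed pointwise by $G$, and of copies of $\Q^p/\Q(1,\dots,1)$. The group $G$ permutes these copies and the images $e_i$ of their standard basis vectors. The sum need not be orthogonal.

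Tile each copy by the parallelepipeds $x+\sum_{j\ne i}[0,1]e_j$, where $x$ is an integer combination of the $e_j$ with coefficient sum divisible by $p$. These are the Voronoi cells of the root lattice, each divided from its centre into $p$ parts. Tile each line by the multiples of a vector. The product is a face-to-face tiling, whose edges are oriented by the spanning vectors. Dilate it by $m$ to get the \emph{big tiles}. Divide each big tile into $m^d$ small ones, forming a set $\mathcal T$.

In this proof $L$ denotes the lattice spanned by the small edges. After dilating, we may assume that $L$ is even and that $P<L\rtimes G$ preserves the big tiling with its orientations. The edges of each small tile form a basis of $L$. The dual basis lies in the set $\Phi\subset L^*$ of the forms $x_i-x_j$ on the copies and $\pm x$ on the lines. This set is unimodular: a member of $\Phi$ in the span of others is an integer combination of them.

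For $\xi\in\Phi$ define a permutation $\sigma_\xi$ of $\mathcal T$. If $\xi$ is constant on a facet of $\tau$, then $\sigma_\xi(\tau)$ is the tile across the facet on which $\xi$ is maximal. Otherwise $\sigma_\xi(\tau)=\tau$. Each tile is a fundamental domain for $L$. So for generic $x$, sending $l\in L$ to the tile containing $x+l$ is a bijection $L\to\mathcal T$. It changes by $\sigma_\xi$ when $x$ crosses $\{\xi\in\Z\}$ positively. Hence \emph{the product of the $\sigma_\xi$ along any loop in $V_0\otimes\R$ is trivial}.

\smallskip\noindent\emph{The orbifold.}
Let $\Lambda=L\perp U$, and let $N\equiv-1$ mod $4t$ be a large prime. Put
\begin{align*}
\Delta_0&=\{\gamma\in\OO:\ \gamma\Lambda=\Lambda,\ \gamma\xi\in\xi+N\Lambda\text{ for all }\xi\in L^*\},\\
\mathcal D_\xi&=\{\eta\in\xi+N\Lambda:\ \langle\eta,\eta\rangle=\langle\xi,\xi\rangle\}\qquad(\xi\in\Phi).
\end{align*}
The group $\Delta_0$ acts trivially on $L/NL$, so it acts on $U/NU$. It contains the reflection $r$ exchanging $u$ and $u^*$. Let $\Delta_1<\Delta_0$ consist of the elements congruent to $1$ or $r$ mod $N$. It is mirrored, and normalized by $G$.

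If $\eta\in\mathcal D_\xi$ and $\eta'\in\mathcal D_{\xi'}$ have hyperplanes with a common finite or ideal point, then $\langle\eta,\eta'\rangle$ is bounded and congruent to $\langle\xi,\xi'\rangle$ mod $N$. So the two numbers are equal. For a finite or ideal point $z$, let $\Phi_z$ be the set of $\xi$ such that some $\eta\in\mathcal D_\xi$ is orthogonal to $z$. By unimodularity, $\Phi_z$ is the intersection of $\Phi$ with a subspace. At a finite point, the hyperplanes therefore form a copy of the linear arrangement $\Phi_z$.

Cut $\HH^n\times\mathcal T$ along all these hyperplanes, and reglue by $\sigma_\xi$ when crossing a hyperplane of $\mathcal D_\xi$ positively. By the relations among the $\sigma_\xi$, the result is a disjoint union of copies of $\HH^n$. The group $\Delta_0\rtimes P$ acts on it, with $\Delta_0$ acting on $\HH^n$ only, and $P$ acting on $\mathcal T$ and, through $G$, on $\HH^n$. Let $O$ be the quotient by $\Delta_1\rtimes P$. It is a finite cover of $\HH^n/(\Delta_1\rtimes G)$. If an element fixes a point, its image in $P$ preserves a finite set of tiles, and so is trivial. Hence $O$ is mirrored.

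\smallskip\noindent\emph{The cusps with $\Phi_z=\Phi$.}
Choose a basis $\xi_i\in\Phi$ of $L^*$, and $\eta_i\in\mathcal D_{\xi_i}$ orthogonal to $z$. The map $\xi_i\mapsto\eta_i$ is an isometric embedding $\varphi$ with $\varphi(L)\subset\Lambda$. As $\Lambda$ pairs integrally with $\varphi(L^*)$, we have $\Lambda=\varphi(L)\perp U'$ with $U'$ even and unimodular. So $U'\cong U$, and $\varphi$ extends to an element of $\Delta_0$ taking $\infty$ to $z$.

The stabilizer of $\infty$ in $\Delta_0$ is the group of translations $NL$, which is trivial mod $N$. The hyperplanes of $\mathcal D_\xi$ through $\infty$ are $\{\xi\in N\Z\}$. Over a horosphere the glued space is $(V_0\otimes\R)\times L$, where $(x,l)$ lies in the tile containing $x/N+l$. The group $NL\rtimes P$ permutes the sheets transitively, and the stabilizer of the sheet $l=0$ acts as the dilate of $P$ by $N$. So these points contribute exactly $\mu=[\Delta_0:\Delta_1]$ cusps, each of class $[P]$.

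Here $\mu$ is the number of units $\nu$ mod $N$ such that some $\gamma\in\Delta_0$ acts on $U/NU$ as $\mathrm{diag}(\nu,\nu^{-1})$. Such a $\gamma$ has determinant $1$ and is trivial on $\Lambda^*/\Lambda$. So it extends by the identity to an even unimodular lattice containing $\Lambda$. Its spinor norm is then a unit at every prime \cite[92:5, 93:20]{OM}. It is also positive, since $\gamma$ preserves $\HH^n$. Hence it is a square, and reducing mod $N$ shows that $\nu$ is a square. Therefore $\mu$ divides $(N-1)/2$, which is prime to $t$.

\smallskip\noindent\emph{The cusps with $\Phi_z\ne\Phi$.}
For $\tau\in\mathcal T$ let $J(\tau)\neq\emptyset$ be the set of its edge directions whose dual form is not in $\Phi_z$. Let $k_j(\tau)\in\Z/m$ be the coordinate of $\tau$ in its big tile along the direction $j$. For $\xi\in\Phi_z$, applying $\sigma_\xi$ changes the dual forms of the shared edges by multiples of $\xi$. So it preserves $J(\tau)$, and the $k_j(\tau)$ with $j\in J(\tau)$.

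Let $s$ be the permutation of $\mathcal T$ that increases these $k_j$ by $1$, inside the same big tile. It commutes with the $\sigma_\xi$ for $\xi\in\Phi_z$, and with the stabilizer of $z$. So it permutes the cusps of $O$ over $z$, preserving their classes. The sum $\sum_{j\in J}k_j\in\Z/m$ is well defined on each of these cusps, and $s$ increases it by $|J|\le d$. Hence every orbit of $s$ has length divisible by $t$. The point groups have order at most $2|G|$, so these cusps contribute zero by Lemma \ref{tors}(2).

\smallskip
Proposition \ref{class}(2) now gives $\mu[P]=0$. Since also $t[P]=0$, we get $[P]=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
We argue by induction on $|G|$, so that $\G_P=0$. If $|G|$ is a prime power or $1$, use Lemma \ref{pgroup}. Otherwise Lemma \ref{tors}(1) applies to two different primes, and $[P]$ is killed by a power of each.
\end{proof}

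This completes the proof of Theorems \ref{main} and \ref{refl}.

\begin{proof}[Proof of Corollary \ref{groups}]
Choose a mirrored $\Gamma>P$ with several cusps, so that the group $H$ of a barrier has infinite covolume. Take $K$ torsion free in the proof of Lemma \ref{cub}. A closed hypersurface of $\HH^n/K$ separates two open parts of the conformal boundary. Add to $K$ a high power of a loxodromic element of $\Gamma$ with a fixed point in each part. We get a convex cocompact group $K'$, and a loop in $\HH^n/K'$ crossing the hypersurface algebraically once.

By Klein combination, $H$ and $j$ sufficiently remote conjugates of $K'$ generate a geometrically finite free product with the single cusp $P$. The $j$ hypersurfaces, with their loops, embed disjointly in its quotient. So some barrier contains them, and we build $R$ from this barrier. Then $\pi_1^{\rm orb}(R)$ maps onto a free group of rank $j$, killing the cusp group and the reflections. For large $j$ we can combine this map with $\omega$ into a surjection onto $F\times\Z/2$ that kills the cusp group and whose kernel lies in $\ker\omega$. The corresponding cover is the required manifold.
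\end{proof}

\begin{thebibliography}{BHW}
\bibitem[BHW]{BHW} N.~Bergeron, F.~Haglund, D.~T.~Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).
\bibitem[CD]{CD} R.~Charney, M.~W.~Davis, \emph{Strict hyperbolization}, Topology 34 (1995).
\bibitem[CR]{CR} J.~G.~Chen, E.~Rizzi, \emph{Cusp-transitive 4-manifolds with every cusp section}, arXiv:2408.05080.
\bibitem[EG1]{EG1} E.~Einstein, D.~Groves, \emph{Relative cubulations and groups with a 2-sphere boundary}, Compos. Math. 156 (2020); arXiv:1902.08140.
\bibitem[EG2]{EG2} E.~Einstein, D.~Groves, \emph{Relatively geometric actions on CAT(0) cube complexes}, J. Lond. Math. Soc. 105 (2022); arXiv:2010.14441.
\bibitem[EGN]{EGN} E.~Einstein, D.~Groves, T.~Ng, \emph{Separation and relative quasi-convexity criteria for relatively geometric actions}, Groups Geom. Dyn. 18 (2024); arXiv:2110.14682.
\bibitem[FZ]{FZ} F.~T.~Farrell, S.~Zdravkovska, \emph{Do almost flat manifolds bound?}, Michigan Math. J. 30 (1983).
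\bibitem[FKS]{FKS} L.~Ferrari, A.~Kolpakov, L.~Slavich, \emph{Cusps of hyperbolic 4-manifolds and rational homology spheres}, Proc. Lond. Math. Soc. 123 (2021).
\bibitem[HW]{HW} F.~Haglund, D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem[Hr]{Hr} G.~C.~Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).
\bibitem[KM]{KM} A.~Kolpakov, B.~Martelli, \emph{Hyperbolic four-manifolds with one cusp}, Geom. Funct. Anal. 23 (2013).
\bibitem[KS]{KS} A.~Kolpakov, L.~Slavich, \emph{Hyperbolic 4-manifolds, colourings and mutations}, Proc. Lond. Math. Soc. 113 (2016).
\bibitem[LR1]{LR1} D.~D.~Long, A.~W.~Reid, \emph{On the geometric boundaries of hyperbolic 4-manifolds}, Geom. Topol. 4 (2000).
\bibitem[LR2]{LR2} D.~D.~Long, A.~W.~Reid, \emph{All flat manifolds are cusps of hyperbolic orbifolds}, Algebr. Geom. Topol. 2 (2002).
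\bibitem[Mc]{Mc} D.~B.~McReynolds, \emph{Controlling manifold covers of orbifolds}, Math. Res. Lett. 16 (2009).
\bibitem[Mi]{Mi} J.~J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).
\bibitem[MM]{MM} A.~Minasyan, L.~Mineh, \emph{Quasiconvexity of virtual joins and separability of products in relatively hyperbolic groups}, Algebr. Geom. Topol. 25 (2025); arXiv:2207.03362.
\bibitem[OM]{OM} O.~T.~O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.
\bibitem[R]{R} E.~Rizzi, \emph{Some cusp-transitive hyperbolic 4-manifolds}, arXiv:2402.13209.
\bibitem[Se]{Se} J.-P.~Serre, \emph{Bounds for the orders of the finite subgroups of $G(k)$}, in Group representation theory, EPFL Press, 2007.
\bibitem[St]{St} M.~Stover, \emph{On the number of ends of rank one locally symmetric spaces}, Geom. Topol. 17 (2013).
\end{thebibliography}

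\end{document}
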